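# An orderable Boone–Higman theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finitely generated group embeds in a finitely presented simple group of homeomorphisms of the line if and only if it is left-orderable and has solvable word problem. The simple group can be taken of type $\mathrm F_\infty$. We prove analogues for torsion-free groups and for finitely presented groups acting on the circle. For finitely generated groups acting on the circle, the analogue is false.

## 1. Introduction

Brothier and Seelig [BS] construct simple groups of type $\mathrm F_\infty$ that act faithfully on the circle but have no piecewise projective action. Earlier, Lodha [L] gave a finitely presented simple group of circle homeomorphisms with no piecewise affine action. The underlying question is how complicated a finitely presented simple group of homeomorphisms of a one-manifold can be. We address it by determining which groups embed in one.

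A countable group embeds in $\mathrm{Homeo}_+(\mathbb R)$ exactly when it is left-orderable, and in $\mathrm{Homeo}_+(S^1)$ exactly when it has a left-invariant circular order. Finitely generated subgroups of finitely presented simple groups have solvable word problem [BH].

**Theorem A.** *Every finitely generated group $G$ with solvable word problem embeds in a simple group $\Gamma$ of type $\mathrm F_\infty$ such that every left order on $G$ extends to $\Gamma$, and $\Gamma$ is torsion-free if $G$ is.*

*In particular, a finitely generated group embeds in a finitely presented simple subgroup of $\mathrm{Homeo}_+(\mathbb R)$ if and only if it is left-orderable and has solvable word problem.*

**Theorem B.** *Every finitely presented group $G$ with solvable word problem embeds in a finitely presented simple group to which every circular order on $G$ extends.*

*In particular, a finitely presented group embeds in a finitely presented simple subgroup of $\mathrm{Homeo}_+(S^1)$ if and only if it is circularly orderable and has solvable word problem.*

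**Theorem C.** *There is a finitely generated circularly orderable group with solvable word problem that embeds in no finitely presented circularly orderable group.*

**Corollary D.**

1. *There are infinitely many isomorphism types of simple groups of type $\mathrm F_\infty$ that act faithfully on the line, hence on the circle, but have no non-trivial action on the circle by piecewise $C^1$ diffeomorphisms.*
2. *There is a left-orderable simple group of type $\mathrm F_\infty$ with no computable left order.*

"Piecewise $C^1$" refers to finitely many closed pieces, so part (1) contains the main theorem of [BS]. The orders in Theorems A and B need not be computable. We do not claim type $\mathrm F_\infty$ in Theorem B.

### Previous results

The Boone–Higman conjecture was proved by OpenAI in 2026 [O1], and with a target of type $\mathrm F_\infty$ in [O2]. Those theorems do not control orders or torsion. The targets in [O2] are twisted Brin–Thompson groups, which contain every finite group and so act faithfully on neither the line nor the circle. Theorem A implies both theorems, and its proof uses neither.

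Hyde and Lodha [HL] found the first finitely presented simple left-orderable groups. These are piecewise linear. Bludov and Glass [BG] embedded every finitely generated left-orderable group with solvable word problem in a simple *subgroup* of a finitely presented left-orderable group. Darbinyan and Steenbock [DS] made that subgroup finitely generated, assuming a computable left order. They asked whether this assumption can be removed, and whether a finitely generated simple left-orderable group with solvable word problem can fail to have a computable left order. Theorem A and Corollary D(2) answer both questions.

### Method

Our simple groups are amalgams $A*_CA'$ over a finitely generated free group. They are simple for the same reason as Camm's amalgams [Ca]. They are orderable because their Bass–Serre trees can be made planar.

The group $A$ is an ascending HNN extension of a group that contains a Higman embedding of itself, built with the rope trick [H]. Combining an ascending extension with the recursion theorem and a length induction is also the strategy of [O1, O2]. Lemma 4.1 adapts the finiteness criterion of [O2]. That paper satisfies the criterion using idempotents over $\mathbb F_2$ and $\mathbb F_3$. We replace these by an order-preserving construction, Proposition 4.2.

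A subgroup $H\le K$ is *relatively convex* if $K/H$ has a $K$-invariant linear order. Besides Bass–Serre theory, the main construction uses four results.

- **[ADS]** In a graph of groups, if each edge group is relatively convex in its vertex groups, then each vertex group is relatively convex in the fundamental group.
- **[BORS, Theorem 1.1]** A finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with solvable word problem. (Apply that theorem with a computable time bound.)
- **[Br, Theorem 2.2]** Suppose a finitely presented group acts freely on a contractible CW complex that is an increasing union of invariant subcomplexes $\mathcal Y_r$, each with finitely many orbits of cells in each dimension. If every $\tilde H_n(\mathcal Y_r)$ dies in some $\tilde H_n(\mathcal Y_{r'})$, then the group is of type $\mathrm F_\infty$.
- **Kleene's recursion theorem.** For every computable transformation $f$ of programs, some program $e$ enumerates the same set as $f(e)$.

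We write $[a,b]=a^{-1}b^{-1}ab$, and "r.e." for "recursively enumerable".

## 2. Orders

If $L\le H\le K$ and $L$ is relatively convex in $H$, then any invariant linear or circular order on $K/H$ lifts lexicographically to $K/L$.

To treat the circle, we consider groups acting on a fixed set $\Omega$. Write $H\preccurlyeq K$ if $H_\omega$ is relatively convex in $K_\omega$ for every $\omega\in\Omega$. Call $K$ *$\Omega$-orderable* if $1\preccurlyeq K$. For Theorem A, $\Omega$ is a point, and these notions are relative convexity and left-orderability.

**Lemma 2.1.**

(a) *The relation $\preccurlyeq$ is transitive. It is preserved by conjugation, and by preimages under homomorphisms compatible with the actions. The kernel of a homomorphism from $K$ to a left-orderable group is $\preccurlyeq K$.*

(b) *The theorem of [ADS] holds for $\preccurlyeq$.*

(c) *A free product of $\Omega$-orderable groups is $\Omega$-orderable, and its factors are $\preccurlyeq$ it. If $K,L$ are $\Omega$-orderable and $H\preccurlyeq K$, then $H*L\preccurlyeq K*L$.*

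*Proof.* Part (a) is immediate. For (b), apply [ADS] to the action of each point stabiliser on the Bass–Serre tree. Part (c) follows from (b), using $K*L=K*_H(H*L)$ for the last claim. ∎

**Lemma 2.2.** *Suppose $A/C$ and $A'/C$ have invariant circular orders and $C$ is left-orderable. Then $A*_CA'$ has a circular order whose restriction to $A$ lifts the order on $A/C$.*

*Proof.* The edges at each vertex of the Bass–Serre tree carry an invariant cyclic order. This embeds each finite subtree in the plane. Walk once around the subtree, recording each edge when it is traversed from its $A$-end to its $A'$-end. The resulting circular orders are compatible with enlarging the subtree. They define an invariant circular order on $(A*_CA')/C$ extending that of $A/C$. Lift it lexicographically. ∎

**Lemma 2.3.** *Let $G$ be finitely presented with solvable word problem. There is a finitely presented $W\ge G$ with solvable word problem, and a finitely generated free subgroup $C_W$ with decidable membership, such that:*

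- *$C_W$ normally generates $W$, and $G\cap C_W=1$;*
- *every circular order on $G$ extends to a $W$-invariant circular order on $W/C_W$.*

*Proof.* Replacing $G$ by $G\times\mathbb Z$, assume it has generators $g_1,\dots,g_d$ of infinite order. Put
$$W=G*F(a_1,\dots,a_d),\qquad C_W=\langle a_i,\ g_i^{-1}a_ig_i^2:1\le i\le d\rangle .$$
Killing $C_W$ kills $W$.

We build a $W$-set. Start with a free $G$-orbit $Go$ and the partial injections $a_i:o\mapsto o,\ g_i^2o\mapsto g_io$. Whenever some $a=a_i^{\pm1}$ is undefined at a point $x$, add a new free orbit $Gx^*$ and set $a(x)=x^*$. Doing this systematically, one point at a time, gives a computable transitive $W$-set.

The stabiliser of $o$ acts freely on the Bass–Serre tree of $W$ with vertex group $G$ and stable letters $a_i$. The quotient graph has one vertex for each $G$-orbit, and is a rose with $2d$ petals and trees attached. So the stabiliser is $C_W$, it is free on the listed generators, and membership in it is decidable.

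Given a circular order on $G$, we extend it during the construction. When setting $a(x)=x^*$, let $y$ be the last point before $x$ in the finite domain of $a$. Insert $gx^*$ immediately after $ga(y)$, for every $g\in G$. Since $G$ acts freely, this is well defined and $G$-invariant. The partial maps remain order-preserving. ∎

If $G$ is circularly orderable and $\Omega=W/C_W$, then $1\preccurlyeq C_W\preccurlyeq W$, because a point stabiliser of a circular order preserves a linear order.

## 3. HNN extensions with linear control

Consider pairs $H\le K$, where $K$ has a computable, possibly infinite, generating alphabet whose letters have non-negative integer *weights*. The weight of a word is the sum of the weights of its letters. A *question* is a word. Its *answer* says whether the word is trivial and whether it lies in $H$.

We say that $(K',H')$ *reduces* to $(K,H)$ if an algorithm answers each question of weight $r$ about $(K',H')$ using finitely many questions of weight $O(r)$ about $(K,H)$. All our algorithms and implied constants are independent of $K$ and $H$.

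Let $\Lambda$ be a finitely generated group with solvable word problem and generators of weight 1. Let $\Theta\le\Lambda$ have decidable membership. Let $B$ be $K*\Lambda$ or $K\times\Lambda$, and let $\theta_0,\theta_1:\Theta\to B$ be homomorphic sections of the projection $\rho:B\to\Lambda$. Assume that, from a $\Lambda$-word of length $r$ lying in $\Theta$, one can compute words for both its images whose $K$-letters have total weight at most $cr$. Put
$$K'=\langle B,z\mid z^{-1}\theta_0(x)z=\theta_1(x)\ (x\in\Theta)\rangle .$$

**Lemma 3.1.**

(a) *Let $H'$ be $H$, or $\langle H,\Lambda\rangle$, or $\langle H,\Lambda,z\rangle$. In the last case assume that $\langle H,\Lambda\rangle$ contains both associated subgroups. Then $H'\cap K=H$, and $(K',H')$ reduces to $(K,H)$.*

*More precisely, take a word with $r$ letters from $\Lambda$ and with $K$-letters of total weight $r_K$. It needs only questions of weight at most $r_K+2cr$. If it lies in $K$, it equals a $K$-word of weight at most $r_K+cr$.*

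(b) *If $K$ is $\Omega$-orderable and $\Lambda$ is left-orderable, then $K\preccurlyeq K'$.*

*Proof.* (a) Normal forms reduce questions about $(B,H)$ and $(B,\langle H,\Lambda\rangle)$ to questions about $(K,H)$ of weight at most the total weight of the $K$-letters.

Extend $\rho$ by $z\mapsto1$ and run Britton reduction. A subword $z^{-1}bz$ with $b\in B$ can be pinched exactly when $\rho(b)\in\Theta$ and $b=\theta_0\rho(b)$. In that case replace it by $\theta_1\rho(b)$. Treat $zbz^{-1}$ symmetrically. Always compute these words from the $\Lambda$-letters of the corresponding part of the input.

At every stage, the current word arises from the input by replacing disjoint subwords $y$ with $\theta_i\rho(y)$. So its $K$-letters weigh at most $r_K+cr$, and those in a test $b=\theta_i\rho(b)$ weigh at most $r_K+2cr$.

The reduced word settles triviality and membership in $H$ or $\langle H,\Lambda\rangle$. In the last case, Britton's lemma shows that $H'$ is the corresponding HNN extension of $\langle H,\Lambda\rangle$. A reduced word lies in $H'$ exactly when all its $B$-syllables lie in $\langle H,\Lambda\rangle$.

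(b) The kernel of $\rho:K'\to\Lambda$ meets the edge groups trivially. It is therefore a free product of a free group and conjugates of $K$, including $K$ itself. Apply Lemma 2.1. ∎

Our main example is a variant of the Higman–Neumann–Neumann embedding. For $i\ge1$ put
$$v_i=u^{3^i}w^{3^i},\qquad \xi_i=\xi_i(u,w,z)=[v_i,z].$$
For a computable family $\eta=(\eta_i)_{i\in I}$ of words in $K$, with $I$ decidable, define
$$T(K;\eta)=\langle K,u,w,z\mid \xi_i=\eta_i\ (i\in I)\rangle .$$

In a reduced product of letters $v_{i_1}^{\pm1},\dots,v_{i_m}^{\pm1}$, each cancelling junction leaves a syllable of length $|3^i-3^j|\ge(3^i+3^j)/2$. The product therefore has length at least $\sum_k3^{i_k}$. So the $v_i$, $i\in I$, freely generate a subgroup $\Theta\le F(u,w)$ with decidable membership.

Thus $T(K;\eta)$ has the form above, with $B=K*F(u,w)$, $\theta_0(v_i)=v_i$ and $\theta_1(v_i)=v_i\eta_i$. Lemma 3.1 applies with constant $c$ whenever each $\eta_i$ has weight at most $c3^i$.

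**Lemma 3.2.** *If $K$ is $\Omega$-orderable, then both associated subgroups are $\preccurlyeq K*F(u,w)$, and $K\preccurlyeq K*F(u,w)\preccurlyeq T(K;\eta)$. If moreover $H\preccurlyeq K$ contains every $\eta_i$, then $T(H;\eta)\preccurlyeq T(K;\eta)$.*

*Proof.* Map $K*F(u,w)$ to $\mathbb Z$ by $K\mapsto0$, $u\mapsto1$, $w\mapsto-1$. The kernel is the free product of the groups $u^jKu^{-j}$ and the free group on $\{u^jw^j:j\ne0\}$. Both $\langle v_i\rangle$ and $\langle v_i\eta_i\rangle$ are free factors of it. Now use Lemma 2.1, noting that $T(K;\eta)=K*_HT(H;\eta)$. ∎

The next lemma supplies one orderable group that can carry out every Higman embedding we need.

**Lemma 3.3.** *Let $X$ be finite. There are a finitely presented left-orderable group $D$ with solvable word problem and a constant $c_D$ with the following property. From a program $e$ enumerating $R_e\subseteq F(X)$, one can compute a finite list $Z_e$ of elements of $D$ and a labelling $\pi:Z_e\to X\cup\{1\}$ such that:*

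(a) *$\pi$ extends to a homomorphism from $\Theta_e=\langle Z_e\rangle$ to $\langle X\mid R_e\rangle$;*

(b) *each member of $R_e$ is obtained by applying $\pi$ letter by letter to a word in $Z_e$ that is trivial in $D$;*

(c) *uniformly in $e$, one can decide whether a $D$-word of length $r$ lies in $\Theta_e$ and, if so, compute an $X$-word of length at most $c_Dr$ for its image.*

*Proof.* Let $r_{e,i}$ be the word that $e$ outputs at step $i$, or $1$ if there is none. Put $E_e=T(F(X);(r_{e,i})_i)$. These groups have uniformly solvable word problem, by Lemma 3.1 with $X$ of weight zero. Killing $u,w,z$ maps $E_e$ onto $\langle X\mid R_e\rangle$.

Let $E=T(\mathop{*}_eE_e;\eta)$, where $\eta$ lists all the generators of the free product. Then $E$ is three-generated and has solvable word problem. Lemma 3.1 and the retraction of the free product onto $E_e$ give $|g|_{E_e}\le|g|_E$ for $g\in E_e$.

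Embed $E$ in a finitely presented group $Q=F/N$ by [BORS], with $F$ free of finite rank. Then $|g|_{E_e}\le c_D|g|_Q$ with $c_D$ independent of $e$. A finite search therefore decides membership in $E_e$ and finds a short representative.

Let $M=\{(f,f')\in F\times F:fN=f'N\}$. This is Mihailova's subgroup, generated by the diagonal and finitely many pairs $(r,1)$. Put
$$D=(F\times F)_1*_M(F\times F)_2 .$$
This group is finitely presented, and has solvable word problem because membership in $M$ is decidable. It maps onto $F\times F$ with free kernel, so it is left-orderable.

Map $D$ onto $Q$ using the first projection on the first factor and the second projection on the second factor. We claim that the kernel is the finitely generated group $J=\langle(1\times F)_1,(F\times1)_2\rangle$. Indeed, $J$ lies in the kernel, $M$ normalises $J$, and $D=JM$. The kernel meets $M$ in $N\times N$, which lies in $J$.

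Let $Z_e$ consist of generators of $J$ and lifts of the generators of $E_e$. Label the lift of $x\in X$ by $x$, and everything else by $1$. Then $\Theta_e$ is the full preimage of $E_e$, which gives (a) and (c). For (b), the lift of $r_{e,i}\xi_i^{-1}$ lies in $J$, so it can be cancelled by a word in the generators of $J$. ∎

## 4. Null homomorphisms

For groups $K,P$, consider the abelian group generated by symbols $[f]$, for $f\in\mathrm{Hom}(K,P)$, subject to
$$[f_1f_2]=[f_1]+[f_2]\quad\text{whenever the images of }f_1,f_2\text{ commute.}$$
Here $f_1f_2$ is the pointwise product. Call $f$ *null* if $[f]=0$. Relations among the symbols are preserved by composing with a homomorphism on $P$, in particular by conjugation.

**Lemma 4.1** (cf. [O2]). *Let $\phi$ be a null injective endomorphism of a finitely generated group $S$. If $A=\langle S,t\mid tgt^{-1}=\phi(g)\rangle$ is finitely presented, then it is of type $\mathrm F_\infty$.*

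*Proof.* For $r\ge1$, let $\mathcal E_r$ be the simplicial set of tuples in $S$ of diameter at most $r$. It is connected, and $S$ acts on it freely with finitely many orbits in each dimension. The union of the $\mathcal E_r$ is contractible.

*Claim.* For all $n,r\ge1$ there are $k,r'$ such that $\phi^k_*:H_n(\mathcal E_r)\to H_n(\mathcal E_{r'})$ is zero.

We induct on $n$. Let $\Delta,i_1,i_2:\mathcal E_r\to\mathcal E_r\times\mathcal E_r$ be the diagonal and the two factor inclusions, with base point $1$. For $\zeta\in H_n(\mathcal E_r)$, the class
$$\delta(\zeta)=\Delta_*\zeta-i_{1*}\zeta-i_{2*}\zeta$$
lies in the natural summand $\tilde H_n(\mathcal E_r\wedge\mathcal E_r)$. By the Künneth theorem, this summand is an extension of a sum of groups $\mathrm{Tor}(H_p,H_q)$ by a sum of groups $H_p\otimes H_q$, all with $0<p,q<n$. Applying the inductive hypothesis twice gives $k,r_1$ such that $\delta(\phi^k_*\zeta)=0$ in $H_n(\mathcal E_{r_1}\times\mathcal E_{r_1})$ for all $\zeta$.

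If $f_1,f_2$ have commuting images, then $(x,y)\mapsto f_1(x)f_2(y)$ is a homomorphism $S\times S\to S$. Hence $f\mapsto f_*\phi^k_*\zeta$ respects the finitely many relations that prove $[\phi]=0$. It does so in some $H_n(\mathcal E_{r'})$ with $r'$ independent of $\zeta$. So $\phi^{k+1}_*\zeta=0$ there, proving the claim.

Choose $l\ge1$ with $\phi(\mathcal E_r)\subseteq\mathcal E_{lr}$ for all $r$. Form $\mathcal Y_r$ by attaching $(A\times_S\mathcal E_r)\times[0,1]$ to $A\times_S\mathcal E_{lr}$ along the inclusion and along $F(a,x)=(at^{-1},\phi x)$. The union of the $\mathcal Y_r$ is a tree of contractible spaces over the Bass–Serre tree, so it is contractible. Each $\mathcal Y_r$ is connected. Put $M_n(r)=\mathbb ZA\otimes_SH_n(\mathcal E_r)$. There are exact sequences
$$M_n(r)\xrightarrow{1-F}M_n(lr)\to H_n(\mathcal Y_r)\to M_{n-1}(r)\xrightarrow{1-F}M_{n-1}(lr).$$

Let $n\ge1$, and let $m\in M_{n-1}(r)$ be the boundary of a class in $H_n(\mathcal Y_r)$. If $n=1$ then $m=0$, since $1-F$ is the boundary map of a tree. If $n>1$ then $m=F^km=0$ after increasing $r$, by the claim. So the class comes from some $m'\in M_n(lr)$ at the increased $r$. After a further increase, $m'$ has the same image as $F^{k'}m'=0$. Both increases are independent of the class, so [Br] applies. ∎

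**Proposition 4.2.** *Let $X$ be finite. Each quotient $K$ of $F(X)$ embeds in a group $K^\sharp$ such that:*

(a) *the inclusion is null;*

(b) *$K^\sharp$ is generated by fixed finite numbers of copies of $K$ and of further letters, subject to the relations of those copies and an r.e. set of relators independent of $K$;*

(c) *$(K^\sharp,H)$ reduces to $(K,H)$ for $H\le K$;*

(d) *if $K$ is torsion-free then so is $K^\sharp$, and if $K$ is left-orderable then it is relatively convex in $K^\sharp$.*

*In (c), the letters of $X$ and all new generators have weight 1, and $K$ may have further weighted letters.*

*Proof.* For homomorphisms $f,f'$ on $K$, write $f/f'$ for the function $k\mapsto f(k)f'(k)^{-1}$. A *square* is an identity $f_{11}/f_{21}=f_{12}/f_{22}$. *Folding* is the map from a free product of copies of $K$ onto $K$. If $a_1,\dots,a_m$ are the inclusions of the factors, the kernel of folding is free on the elements $(a_i/a_{i+1})(k)$ with $k\ne1$.

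*Step 1: four squares.* Take two copies of $K*K*K$, with inclusions $a_i$ and $b_i$. Let $\Lambda$ be their amalgam along the folding kernels, identified by
$$a_1/a_2=b_2/b_3,\qquad a_2/a_3=b_1/b_2. \tag{1}$$
The amalgamated subgroup $V$ is free on $g_k=(a_1/a_2)(k)$ and $h_k=(a_2/a_3)(k)$, for $k\neq1$. It is normal, and $\Lambda/V=K*K$. The elements $g_kh_k$ and $h_kg_k$ freely generate a subgroup $U\le V$.

Adjoin a copy $\iota(K)$ commuting with $a_3(K)$, obtaining
$$B=\Big(\mathop{*}_{\Lambda/a_3(K)}K\Big)\rtimes\Lambda .$$
Let $P$ be the HNN extension of $B$ in which $\tau$ conjugates $g_kh_k$ to $g_kh_k\iota(k)^{-1}$ and commutes with $h_kg_k$, for every $k$. Both associated subgroups are sections over $U$ of the projection $\rho:B\to\Lambda$. The new relations say
$$a_1^\tau/a_3^\tau=a_1/(\iota a_3),\qquad b_1^\tau/b_3^\tau=b_1/b_3. \tag{2}$$
Identify $K$ with $\iota(K)$. If $K$ is left-orderable then so is $\Lambda$, and $K$ is relatively convex in $P$ by the proof of Lemma 3.1(b).

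*Step 2: $(P,H)$ reduces to $(K,H)$.* Extend folding to $P$ by killing $\iota(K)$ and $\tau$. Given a word of weight $r$, let $\mathcal X\subseteq K$ be the set of folds of its prefixes. Questions of weight at most $r$ decide which of these coincide.

A *path* is an expression $f_1(x_0^{-1}x_1)\cdots f_m(x_{m-1}^{-1}x_m)$, with vertices $x_i\in\mathcal X$ and each $f_i$ among the $a$'s and $b$'s. The $\Lambda$-letters of any subword form a path. A path in the $a$'s lies in $V$ exactly when $x_m=x_0$. It is then a word in the $g_k,h_k$ for which $x_0k$ is one of its vertices. So it can be rewritten as a closed path in the $b$'s with no new vertices. The same holds with $a$ and $b$ exchanged.

The normal form algorithm for $\Lambda$ therefore runs on paths with no further questions. It decides whether a path is trivial, lies in $a_3(K)$, or lies in $U$. In the last case it finds the reduced expression in the basis of $U$, and each subscript $k$ that occurs has $x_0k$ a vertex of the path.

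Now run Britton reduction as in Lemma 3.1. When a subword $y$ is replaced by a section of $\rho(y)\in U$, the replacement is a closed path with letters $\iota(k)^{\pm1}$ inserted. Each such $k$ is the fold of a prefix of $y$. Distinct prefixes of a reduced word in $U$ lie in distinct cosets of $a_3(K)$. So the replacement contributes at most two such letters to each free factor of $\mathop{*}_{\Lambda/a_3(K)}K$.

The replaced subwords are disjoint. Hence in each word that we test in $B$, the letters belonging to any one free factor have total weight at most $r+2r+2r$. We can sort the letters into factors by testing subpaths for membership in $a_3(K)$. So questions of weight at most $5r$ suffice.

*Step 3: making a square additive.* Let $\Lambda'=(K*K)\times(K*K)$, with inclusions $d_1,d_2$ and $d_1',d_2'$. Let $\Theta$ consist of the pairs with equal folds, and put $d_{ij}=d_id_j'$.

The group generated by four copies of $K$ subject to one square is the double of $K*K$ along the folding kernel. It is an extension of $K*K$ by that kernel. So is $\Theta$, through its second projection. Comparing the two extensions shows that the $d_{ij}$ identify this group with $\Theta$.

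Thus a square $(f_{ij})$ in $P$ defines $\psi:\Theta\to P$ with $\psi\circ d_{ij}=f_{ij}$. Form
$$\langle P\times\Lambda',z\mid z^{-1}xz=x\psi(x)\ (x\in\Theta)\rangle .$$
In this group $[d_{ij}^z]=[d_{ij}]+[f_{ij}]$. Since $[d_{ij}]=[d_i]+[d_j']$, the alternating sums of the $[d_{ij}]$ and of the $[d_{ij}^z]$ vanish. Therefore
$$[f_{11}]-[f_{21}]=[f_{12}]-[f_{22}].$$

If $(x,y)\in\Theta$ has common fold $k$, then $(x,y)=(x,d_1'(k))\,d_{11}(k)^{-1}(d_1(k),y)$. This is a word of length at most $2(|x|+|y|)$ in the letters $d_{ij}(X)$. So Lemma 3.1 applies. The word problem in $\Lambda'$ and membership in $\Theta$ are answered by questions about $K$ of no greater weight.

Apply Step 3 successively to the four squares (1) and (2), and call the result $K^\sharp$. Properties (b), (c) and (d) follow from the construction. By (1), $[a_1]-[a_3]=[b_1]-[b_3]$. Conjugating this by $\tau$ and using (2) gives $[a_1]-[a_3]-[\iota]=[b_1]-[b_3]$. Hence $[\iota]=0$. ∎

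## 5. A group that contains its own Higman embedding

We prove Theorems A and B together.

- **Case A.** Put $W=C_W=1$ and $G_0=G$.
- **Case B.** Take $W$ and $C_W$ from Lemma 2.3, and put $G_0=1$.

Let $X=X_W\sqcup\{\alpha,\beta,\gamma\}$, where $X_W$ is a finite generating set of $W$, empty in Case A. Let $\kappa:F(X)\to W$ kill $\alpha,\beta,\gamma$. All groups will act on $\Omega=W/C_W$ through $\kappa$. Take $D$ from Lemma 3.3.

Let $Y$ consist of the letters $t,u,w,z,\alpha,\beta$ together with a basis of $C_W$. Let $F'$ be free on a disjoint copy $Y'$ of $Y$. Introduce letters $y'_j$, for $y\in Y$ and $j\ge0$, called *constants*. For $f\in F(Y)$, write $f'$ and $f'_j$ for the same word in the letters $y'$ and $y'_j$ respectively.

### Requests

A *request* consists of a letter $y\in Y$ and a sequence, of even length $\ell\ge2$, of triples $(a,n,b)$ with integers $a,b\ge0$ and $n\in F(X)$. It will ask that $y$ lie in the normal closure of a certain element of $\Gamma$.

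Fix a program $e$. Regard it as enumerating a set $R_e\subseteq F(X)$ and a set of requests.

Code the triples (request, $\nu$, $m$), with $1\le\nu\le\ell$ and $m\ge1$, by positive integers $k$. Write $(a_k,n_k,b_k)$ for the $\nu$-th entry of the request, and choose the computable coding so that $k\ge|n_k|$. Let $k^\pm$ be the code with $\nu$ replaced by $\nu\pm1$ modulo $\ell$. Put $y_k=y$ if $\nu=\ell$, and $y_k=1$ otherwise.

Let $J_e$ be the decidable set of codes whose request is first output by $e$ at step $m$. Define words in $Y$ by
$$\lambda_k=t^{-a_k-1}\xi_{2k}\,t^{a_k+1},\qquad \mu_k=t^{-b_k-1}\xi_{2k+1}\,t^{b_k+1},$$
and words in the constants by
$$p_k=(\mu_{k^-})'_{a_k},\qquad q_k=(\lambda_{k^+}y_k)'_{b_k}.$$

### The operator $\Phi$

Let $K$ be a quotient of $F(X)$. Put $K^0=K^\sharp$ in Case A and $K^0=K$ in Case B. Consider the following finite list of symbols: the generators of $K^0$, of $D$ and of $G_0$, the letters of $Y'$, and $s,u,w,z$. Number them $M+1,M+2,\dots$, where $M$ will be fixed in Proposition 5.1(c).

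The *name* of the $i$-th symbol is the word $\xi_i(\alpha,\beta,\gamma)\in F(X)$. There is one exception: if the symbol is a generator $x\in X_W$ of $K$, its name is $\xi_i(\alpha,\beta,\gamma)\,x$.

Taking names in the copies of $K$ inside $K^0$ gives endomorphisms $\phi=\phi_1,\phi_2,\dots$ of $F(X)$. Here $\phi$ corresponds to $K$ itself, and $\kappa\phi=\kappa$. From now on the constant $y'_j$ abbreviates $\phi^j(\text{name of }y')$. Give the letters of $X$ weight 1 and the constants weight 0.

Let $C(K)\le K$ be generated by the words $\phi^j(y)$, for $j\ge0$ and $y\in(Y\setminus\{t\})\cup Y'$. Here $u,w,z$ and the letters of $Y'$ stand for their names.

For $d\in Z_e$, let $\pi^0(d)=\pi(d)$ if $\pi(d)\in X_W$, and $\pi^0(d)=1$ otherwise. Put $H^0=C(K)$ and define pairs $(K^i,H^i)$ as follows. The words $\pi(d),\pi^0(d),n_k,p_k,q_k$ are evaluated in $K$.

1. $K^1=\langle K^0\times D,s\mid s^{-1}d\pi^0(d)s=d\pi(d)\ (d\in Z_e)\rangle$, and $H^1=C(K)$.
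2. $K^2=K^1*G_0*W*F'$, and $H^2=H^1*C_W*F'$.
3. $K^3=K^2*F(h_k:k\in J_e)$, and $H^3=\langle H^2,\ h_k,\ n_k^{-1}h_kn_k\ (k\in J_e)\rangle$.
4. $K^4=T(K^3;\eta)$ with letters $u,w,z$, and $H^4=\langle H^3,u,w,z\rangle$, where
$$\eta_{2k}=p_k^{-1}h_k,\qquad\eta_{2k+1}=n_k^{-1}h_kn_kq_k^{-1}\qquad(k\in J_e).$$
5. $K^5$ is obtained by adjoining $\alpha,\beta,\gamma$ and equating each symbol with its name, and $H^5=\langle H^4,\alpha,\beta\rangle$. The letters of $X_W$ in names refer to the factor $W$ of Step 2.

Step 5 is an instance of the construction $T$. The group $\Phi(K)=K^5$ is generated by $\alpha,\beta,\gamma$ and the new copy of $X_W$, so it is again a quotient of $F(X)$.

Eliminating the symbols and the $h_k$ gives
$$K=\langle X\mid P\rangle\quad\Longrightarrow\quad\Phi(K)=\Big\langle X\ \Big|\ R_0(e)\cup\bigcup_i\phi_i(P)\Big\rangle, \tag{3}$$
where $R_0(e)$ is r.e. uniformly in $e$ and independent of $K$. The set $R_0(e)$ lies in $\ker\kappa$. It includes the relators of $W$ and the relations
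$$\phi(n_k)^{-1}\,\phi(p_k)\xi_{2k}\,\phi(n_k)=\xi_{2k+1}\phi(q_k)\qquad(k\in J_e). \tag{4}$$

Let $R(e)$ be the closure of $R_0(e)$ under the $\phi_i$, and put $S=\langle X\mid R(e)\rangle$. By (3), $\Phi(S)=S$.

Call $e$ *consistent* if $R_e=R(e)$. Call $K$ *admissible* if it is a quotient of $S$ through which $\kappa$ factors. Both $S$ and $W$ are admissible, and by (3), $\Phi$ preserves admissibility.

**Proposition 5.1.** *Let $e$ be consistent and $K$ admissible.*

(a) *We have $K\le K^0\le\dots\le K^5$, $H^{i+1}\cap K^i=H^i$, and $H^5=C(\Phi(K))$.*

(b) *If $n_k\notin C(K)$ for all $k\in J_e$, then $C(\Phi(K))=C(K)*F((Y\setminus\{t\})\cup Y')$.*

(c) *For a suitable $M$, independent of $e$ and $K$, a question of weight $r$ about $(\Phi(K),C(\Phi(K)))$ reduces to questions of weight at most $r/2$ about $(K,C(K))$. The algorithm is computable from $e$.*

(d) *Suppose $G_0$ is left-orderable, $1\preccurlyeq C_W\preccurlyeq W$, and $1\preccurlyeq C(K)\preccurlyeq K$. Then $K\preccurlyeq K^0\preccurlyeq\dots\preccurlyeq K^5$ and $1\preccurlyeq H^5\preccurlyeq K^5$.*

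*Proof.* By consistency, $\pi$ defines a homomorphism $\Theta_e\to K$. The map $\pi^0$ is its composite with $K\to W\to K$. So Step 1 is an instance of Lemma 3.1 with constant $c_D$. The constants lie in $C(K)$, so in Step 4 every $\eta_i$ lies in $H^3$, and $H^4=T(H^3;\eta)$.

For Step 3, the kernel $E$ of the retraction $K^3\to K^2$ is free on the elements $gh_kg^{-1}$, $g\in K^2$. The group $H^2$ permutes this basis freely. So $E\rtimes H^2$ is the free product of $H^2$ and the free group on a set of orbit representatives. The subgroup $H^3$ is generated by $H^2$ and the basis elements with $g\in H^2\cup H^2n_k^{-1}$. Hence it is a free factor of $E\rtimes H^2$, and it meets $K^2$ in $H^2$.

(a) This follows from these observations and Lemma 3.1. For the last equality, note that $h_k=p_k\xi_{2k}$ and $n_k^{-1}h_kn_k=\xi_{2k+1}q_k$.

(b) The cosets $H^2$ and $H^2n_k^{-1}$ are now distinct, so $H^3=H^2*F(\eta_i)$. Eliminating the $\eta_i$ gives $H^4=H^2*F(u,w,z)$. Finally $H^5=H^4*F(\alpha,\beta)$.

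(c) Give the generators of $W$ and $F'$ in Step 2 weight 0, give $h_k$ weight $k$, and give all other new generators weight 1.

A reduced word $g_0h_{k_1}^{\pm1}g_1\cdots h_{k_m}^{\pm1}g_m$ in $K^3$ lies in $H^3$ exactly when $g_0\cdots g_m\in H^2$ and $g_0\cdots g_{i-1}\in H^2\cup H^2n_{k_i}^{-1}$ for every $i$. Since $|n_k|\le k$, Step 3 is a reduction. In Step 4, each $\eta_i$ has weight at most $3^i$. Together with Proposition 4.2, Lemma 3.1 and free product normal forms, this shows that $(K^4,H^4)$ reduces to $(K,C(K))$. The constant $c_0$ of this reduction is independent of $e$, $K$ and $M$.

In a question about $\Phi(K)$, the letters of $X_W$ and the constants are letters of $K^4$ of weight zero. Indeed $y_0'$ lies in $F'$, and $y'_{j+1}$ is the constant $y'_j$ of $K$. So Lemma 3.1 applies to Step 5 with $r_K=0$ and $c=3^{-M}$. Choose $M$ with $2\cdot3^{-M}c_0\le1/2$.

(d) The first chain follows from Proposition 4.2(d) and Lemmas 3.1(b), 2.1(c) and 3.2. In particular every $K^i$ is $\Omega$-orderable, and $H^1\preccurlyeq K^1$. Lemma 2.1 then gives $H^2\preccurlyeq K^2$ and $H^3\preccurlyeq E\rtimes H^2\preccurlyeq K^3$. Lemma 3.2 gives $H^4\preccurlyeq K^4$ and then $H^5\preccurlyeq K^4*F(\alpha,\beta)\preccurlyeq K^5$. ∎

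Put $K_0=W$ and $K_{j+1}=\Phi(K_j)$. By (3) and induction, $K_j$ is a quotient of $K_{j+1}$ and of $S$, compatibly with the generators $X$.

For consistent $e$, Proposition 5.1(a) shows that $\phi$ is an injective endomorphism of $S$. Define
$$A=\langle S,t\mid tgt^{-1}=\phi(g)\ (g\in S)\rangle,\qquad C=\langle Y\cup Y'\rangle=\langle C(S),t\rangle .$$

**Proposition 5.2.** *Let $e$ be consistent.*

(a) *All questions about $(S,C(S))$ are answered by a procedure computable from $e$.*

(b) *Each question has the same answer in $(S,C(S))$ as in $(K_j,C(K_j))$ for all large $j$.*

(c) *$C\cap S=C(S)$.*

(d) *$A$ is finitely presented. In Case A it is of type $\mathrm F_\infty$.*

*Proof.* Inside $\Phi(K)$ we have $\langle K,F'\rangle=K*F'$. By induction, the constants freely generate a free subgroup of $C(S)$, and those with subscript less than $j$ do so in $C(K_j)$. This proves (a) and (b) for questions of weight zero.

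For positive weight, apply Proposition 5.1(c) to $S=\Phi(S)$. It asks finitely many questions of smaller weight, so recursion proves (a). By induction, those questions have the same answers in $K_j$ for large $j$. The algorithm then runs identically for $K_{j+1}=\Phi(K_j)$, which proves (b).

An element $g\in S$ lies in $C$ exactly when some $\phi^j(g)$ lies in $C(S)$. By Proposition 5.1(a), $\phi^{-1}(C(S))=C(S)$. This gives (c).

For (d), keep only the following finitely many relations:

- $txt^{-1}=\phi(x)$ for $x\in X$;
- finite presentations of $W$ and $D$;
- the commutators of $\phi(X)$ with the generators of $D$;
- the $s$-relations of Step 1.

Given $r\in R_e$, multiply the $s$-relations along the word supplied by Lemma 3.3(b). This yields $s^{-1}\phi(r^0)s=\phi(r)$, where $r^0$ is $r$ with $\alpha,\beta,\gamma$ deleted. Since $\kappa(r)=1$, the word $r^0$ is a relation of $W$. So $\phi(r^0)=1$, hence $\phi(r)=1$, and hence $r=1$. Thus these relations present $A$.

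In Case A, $\phi$ factors through the inclusion $S\to S^\sharp$, so it is null. Lemma 4.1 applies. ∎

## 6. The simple group

For any program $e$, let $f(e)$ be a program that enumerates $R(e)$, together with every request for which the procedure of Proposition 5.2(a) halts and reports that none of its words $n$ lies in $C(S)$. The procedure can be run whether or not $e$ is consistent.

By the recursion theorem, fix $e$ enumerating the same set as $f(e)$. Then $e$ is consistent, so the procedure is correct. Therefore:

> $e$ enumerates exactly those requests none of whose words $n$ lies in $C(S)$.

Iterating Proposition 5.1(b) shows that $C(S)$ is free on the elements $t^jyt^{-j}$, for $j\ge0$ and $y\in(Y\setminus\{t\})\cup Y'$. Hence $C$ is free on $Y\cup Y'$.

Take a copy $A'$ of $A$, with an isomorphism $\sigma:A\to A'$, and put
$$\Gamma=\langle A,A'\mid\sigma(y)=y',\ \sigma(y')=y\ \ (y\in Y)\rangle=A*_CA'.$$
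The map $\sigma$ extends to an involution of $\Gamma$. The group $\Gamma$ contains $G$, through Step 2 for $S=\Phi(S)$. It is finitely presented, and in Case A it is of type $\mathrm F_\infty$.

**Proposition 6.1.** *$\Gamma$ is simple.*

*Proof.* First, $C$ normally generates $A$. Killing $C$ kills $W$, $\alpha$ and $\beta$. It therefore kills every name. So it kills $\phi(X)$, and hence $X$. It follows that $C$ normally generates $\Gamma$.

Second, $C$ contains no non-trivial normal subgroup of $A$. Since $C$ is non-abelian free, such a subgroup would contain a non-trivial element with $t$-exponent sum zero. After conjugating by a power of $t$, it would contain some $c\ne1$ in $K=\phi(S)\le\Phi(K)=S$. But $s^{-1}cs\in K^1\setminus K^0$ by Britton's lemma, whereas $C\cap K^1=C(K)$.

Now let $1\ne\mathcal N\trianglelefteq\Gamma$. We claim that $\mathcal N$ contains a cyclically reduced element of length at least two. If not, it meets $A$ or $A'$ non-trivially, say $A$. It then contains some $a\in A\setminus C$, and hence $[a,\sigma(a)]$, which is such an element. So after conjugation $\mathcal N$ contains
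$$g=g_1\sigma(g_2)g_3\cdots\sigma(g_\ell),\qquad g_\nu\in A\setminus C,\quad\ell\text{ even}.$$

Write each $g_\nu$ as $t^{-a}nt^b$ with $a,b\ge0$ and $n\in S$. Then $n\notin C(S)$. For any $y\in Y$, these triples therefore form a request enumerated by $e$. Let $k\in J_e$ be the code of its $\nu$-th entry. In $A$ we have
$$g_\nu=t^{-a_k-1}\phi(n_k)t^{b_k+1},$$
$$\phi(p_k)=t^{a_k+1}\mu'_{k^-}t^{-a_k-1},\qquad\phi(q_k)=t^{b_k+1}(\lambda_{k^+}y_k)'t^{-b_k-1}.$$
So relation (4) reads
$$g_\nu^{-1}(\mu'_{k^-}\lambda_k)g_\nu=\mu_k(\lambda_{k^+}y_k)'.$$

Put $c_\nu=\mu'_{k^-}\lambda_k$. Then $g_\nu^{-1}c_\nu g_\nu=\sigma(c_{\nu+1})$ for $\nu<\ell$, and $g_\ell^{-1}c_\ell g_\ell=\sigma(c_1y)$. Apply $\sigma$ to the equations with $\nu$ even, and compose them all. The result is $g^{-1}c_1g=c_1y$. Thus $y=[c_1,g]\in\mathcal N$.

So $Y\subseteq\mathcal N$. The same argument applied to $\sigma(\mathcal N)$ gives $Y'\subseteq\mathcal N$. Hence $C\le\mathcal N$, and $\mathcal N=\Gamma$. ∎

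## 7. Ordering $\Gamma$

Extend $\kappa$ to $A$ by $t\mapsto1$, and let $A_o=\kappa^{-1}(C_W)$. In Case A this is all of $A$.

**Proposition 7.1.** *Suppose $G$ is left-orderable in Case A, or circularly orderable in Case B. Then $C$ is relatively convex in $A_o$.*

*Proof.* By Proposition 5.1(d) and induction, $C(K_j)\preccurlyeq K_j$. Let $K_\infty$ be the union of the $K_j$ along the embeddings $\phi:K_j\to K_{j+1}$, and let $C_\infty=\bigcup C(K_j)$. Then $C_\infty\cap K_j=C(K_j)$. Taking an ultralimit of orders gives $C_\infty\preccurlyeq K_\infty$.

Let $N=\bigcup_{j\ge0}t^{-j}St^j$ and $N_o=N\cap A_o$. Define $q:N\to K_\infty$ by sending $t^{-j}gt^j$ to the image of $g$ in $K_j$. Then $L=q^{-1}(C_\infty)$ is relatively convex in $N_o$. Put $L_j=t^jLt^{-j}$ for $j\in\mathbb Z$.

For $g\in S$ and $j\ge0$, we have $g\in L_j$ exactly when the image of $g$ in $K_j$ lies in $C(K_j)$. Every element of $N$ is conjugate into $S$ by a power of $t$. Using the quotient maps $K_{j+1}\to K_j$, the equality $K_0=W$, and Proposition 5.2(b) and (c), we obtain
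$$L_{j+1}\le L_j,\qquad\bigcup_jL_j=N_o,\qquad\bigcap_jL_j=N\cap C.$$

Fix an invariant order on $N_o/L$, and transport it to each $N_o/L_j$ by conjugation by $t^j$. Compare two distinct cosets of $N\cap C$ in $N_o/L_j$, for the least $j$ at which their images differ. This lexicographic order on $N_o/(N\cap C)=A_o/C$ is invariant under $N_o$ and under $t$. ∎

*Proof of Theorem A.* We have shown that $\Gamma$ is simple, is of type $\mathrm F_\infty$, and contains $G$.

If $G$ is torsion-free, then so is each $K_j$, by induction. By Proposition 5.2(b), so is $S$. Hence so are $A$ and $\Gamma$.

Suppose $G$ is left-orderable. Since $C$ is free and relatively convex in $A$, the group $A$ is left-orderable. By [ADS], $A$ is relatively convex in $\Gamma$. So every left order on $A$ extends to $\Gamma$.

It remains to extend a given order from $G$ to $A$. The homomorphism $N\to K_\infty$, $g\mapsto q(t^{-1}gt)$, maps $G$ identically onto its copy in $K_1$. We have $G\preccurlyeq K_1\preccurlyeq K_2\preccurlyeq\cdots$, so the order extends to $K_\infty$. It lifts lexicographically to $N$, since the kernel is left-orderable. It then extends to $A=N\rtimes\mathbb Z$. ∎

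*Proof of Theorem B.* By Lemma 2.3, a circular order on $G$ extends to an invariant circular order on $W/C_W=A/A_o$. By Proposition 7.1, this lifts to $A/C$. Use the corresponding order on $A'/C$ and apply Lemma 2.2. ∎

## 8. The counterexample and the corollary

*Proof of Theorem C.* Take disjoint, recursively inseparable r.e. sets $P_+,P_-$ of positive integers. Enumerate their union without repetition as $i_1,i_2,\dots$, and put $\epsilon_k=\pm1$ according as $i_k\in P_\pm$. Let
$$K=\langle a_0,a_1,\dots,s_1,s_2,\dots\mid a_i^3=1,\ s_k^{-1}a_{i_k}s_k=a_0^{\epsilon_k}\rangle .$$
This group has solvable word problem by Britton's lemma.

Let $\eta_1,\eta_2,\dots$ list its generators. Put $B=K*F(u,w)$ and $V=\langle v_i\eta_i\rangle$. Let $G$ be the amalgam of $B$ and $F(u',w')$ that identifies $v_i\eta_i$ with $v_i(u',w')$. It is generated by $u,w,u',w'$. Membership in the amalgamated subgroups is decidable as in Section 3, so $G$ has solvable word problem.

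Let $K$ act on $\Omega=S^1$ as follows. The $s_k$ act trivially, and $a_i$ rotates by $-1/3$ if $i\in P_-$ and by $1/3$ otherwise. The point stabilisers are free, so $K$ is $\Omega$-orderable.

Identify $S^1$ with $\mathbb R\cup\{\infty\}$ so that the $K$-orbit of $0$ lies in $[0,1)$. Let $w(x)=x+1$. Choose points $x_n\in[n,n+1)$, for $n\in\mathbb Z$, with $x_0=0$ and $x_{3^i}=w^{3^i}\eta_i(0)$. Let $u$ be an increasing homeomorphism with $u(x_{n+1})=x_n$. Then $V$ fixes $0$.

By Lemma 3.2, $V$ is relatively convex in the stabiliser of $0$ in $B$. So $B/V$ has an invariant circular order. The coset space on the other side has an invariant linear order, hence a circular one. By Lemma 2.2, $G$ is circularly orderable.

Suppose $G\le H\le\mathrm{Homeo}_+(S^1)$ with $H$ finitely presented. The group $\tilde H$ of lifts to the line is a finitely presented, torsion-free central extension of $H$ by the unit translation $\zeta$. Lift a word for $a_i$ to an element $\tilde a_i$. Enumerating relations finds the integer $m_i$ with $\tilde a_i^3=\zeta^{m_i}$.

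The residue of $m_i$ modulo 3 is independent of the lift, is invariant under conjugation, and changes sign under inversion. It is non-zero because $\tilde H$ is torsion-free. So the decidable set $\{i:m_i\equiv m_0\pmod 3\}$ separates $P_+$ from $P_-$, a contradiction. ∎

*Proof of Corollary D.* (1) The group $\Lambda=\langle a,b,c\mid a^2=b^3=c^7=abc\rangle$ is non-trivial, perfect and left-orderable [T]. It has solvable word problem, being a central extension of a triangle group by $\mathbb Z$. Apply Theorem A to $\Lambda_1\times\Lambda_2$, a product of two copies of $\Lambda$.

A non-trivial action of $\Gamma$ on the circle is faithful and preserves orientation. We claim that one of the two factors has a global fixed point. If $\Lambda_1$ has a finite orbit, it fixes that orbit pointwise, because it is perfect. Otherwise $\Lambda_1$ has a unique minimal set, which $\Lambda_2$ preserves. Collapsing the gaps gives a circle on which $\Lambda_1$ acts minimally. The centraliser of a minimal action acts freely, so it is abelian by Hölder's theorem (see [Gh] for these facts). Thus $\Lambda_2$ acts trivially on the collapsed circle, and fixes a point of the original one.

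Now suppose the action is piecewise $C^1$. Take an endpoint of a component of the complement of that factor's fixed set. The one-sided germs there form a non-trivial finitely generated group of $C^1$ germs. By Thurston's stability theorem [T], this group surjects onto $\mathbb Z$. That contradicts the perfectness of $\Lambda$.

Given finitely many such simple groups, consider the sets $\{i:\xi_i(u,w,z)=1\}$ as $(u,w,z)$ ranges over triples in them. These form a uniformly decidable family, so by diagonalisation some decidable set $P$ is not among them. Let $\eta_i\in\mathbb Z$ be trivial for $i\in P$ and a generator otherwise. Then $T(\mathbb Z;\eta)$ is left-orderable, has solvable word problem, and embeds in none of the given groups. Applying Theorem A to $\Lambda_1\times\Lambda_2\times T(\mathbb Z;\eta)$ gives a new isomorphism type.

(2) Darbinyan [D] constructed a finitely generated left-orderable group with solvable word problem and no computable left order. Apply Theorem A to it. ∎

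## References

- [ADS] Y. Antolín, W. Dicks, Z. Šunić, *Left relatively convex subgroups*, in Topological Methods in Group Theory, LMS Lecture Note Ser. 451 (2018).
- [BG] V. Bludov, A. Glass, *Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup*, Proc. London Math. Soc. 99 (2009).
- [BH] W. Boone, G. Higman, *An algebraic characterization of groups with soluble word problem*, J. Austral. Math. Soc. 18 (1974).
- [BORS] J.-C. Birget, A. Olshanskii, E. Rips, M. Sapir, *Isoperimetric functions of groups and computational complexity of the word problem*, Ann. of Math. 156 (2002).
- [Br] K. Brown, *Finiteness properties of groups*, J. Pure Appl. Algebra 44 (1987).
- [BS] A. Brothier, R. Seelig, *Finitely presented simple groups with no piecewise projective actions*, arXiv:2512.18943.
- [Ca] R. Camm, *Simple free products*, J. London Math. Soc. 28 (1953).
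- [D] A. Darbinyan, *Computability, orders, and solvable groups*, J. Symb. Log. 85 (2020).
- [DS] A. Darbinyan, M. Steenbock, *Embeddings into left-orderable simple groups*, arXiv:2005.06183.
- [Gh] É. Ghys, *Groups acting on the circle*, Enseign. Math. 47 (2001).
- [H] G. Higman, *Subgroups of finitely presented groups*, Proc. Roy. Soc. London A 262 (1961).
- [HL] J. Hyde, Y. Lodha, *Finitely presented simple left-orderable groups in the landscape of Richard Thompson's groups*, arXiv:2302.04805.
- [L] Y. Lodha, *A finitely presented infinite simple group of homeomorphisms of the circle*, arXiv:1710.06220.
- [O1] OpenAI, *Finite algebraic envelopes and the Boone–Higman conjecture*, preprint (2026), github.com/openai/math.
- [O2] OpenAI, *Simple $F_\infty$ overgroups of groups with decidable word problem*, preprint (2026), github.com/openai/math.
- [T] W. Thurston, *A generalization of the Reeb stability theorem*, Topology 13 (1974).
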